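\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bL}{\mathbb L}
\newcommand{\bN}{\mathbf N}
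\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sv}{\mathsf v}
\newcommand{\tr}{\mathsf t}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Knotted uniformly rotating Euler flows]{Knotted uniformly rotating Euler flows\\ with compactly supported Lipschitz vorticity}
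\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every torus knot, we construct a classical finite-energy solution of the 3D incompressible Euler equations which moves by a uniform screw motion and whose vorticity is supported exactly on a thin tube of that knot type. The velocity is of class $C^{1,1}$. Thus the knotted vortices predicted by Kelvin in 1875 exist in a class where the Euler equations are well posed. The solutions are built from uniformly rotating planar flows, and their vorticity varies across a Cantor family of invariant tori of positive measure. We also show that, unlike in the plane, such flows cannot have compactly supported velocity.
\end{abstract}

\maketitle

\section{Introduction}

An ideal fluid filling three-dimensional space obeys the incompressible Euler equations
\begin{equation}\label{E.Euler}
\pd_t v+v\cdot\nabla v+\nabla P=0\,,\qquad \Div v=0\qquad\text{in }\RR^3\times\RR\,.
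\end{equation}
Given a unit vector $e$ and constants $\Om\neq0$ and $c$, let $\cR_t$ be the screw motion generated by the Killing field $\xi(x):=\Om\, e\times x+c\,e$. We say that a solution is \emph{uniformly rotating}, with angular velocity~$\Om$ and drift~$c$, if it is the push-forward
\[
v(\cdot,t)=(\cR_t)_*u
\]
of a fixed divergence-free field $u$. Writing $\omega:=\curl u$, one has $\pd_tv=-\omega\times\xi-\nabla(u\cdot\xi)$ at $t=0$. Hence $u$ generates such a solution exactly when
\begin{equation}\label{E.relative}
\omega\times(u-\xi)\quad\text{is a gradient.}
\end{equation}

In the plane, rotating solutions abound. Besides the classical patches of Kirchhoff and Burbea~\cite{Burbea}, there are co-rotating polygons of patches~\cite{Turkington,HM,Garcia} and smooth solutions with compactly supported vorticity~\cite{CCG,RS}. Enciso, Fern\'andez and Ruiz~\cite{EFR} obtained $C^k$ rotating flows of finite energy that are not locally radial, by gluing a compactly supported stationary flow into a region of rigid rotation. Enciso and Fern\'andez~\cite{EF} later obtained $C^\infty$ examples.

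Much less is known in three dimensions, where the standard constructions rely on a continuous symmetry. Vortex rings~\cite{Fraenkel}, time-periodic leapfrogging rings~\cite{GHH} and the compactly supported steady flows of~\cite{Gavrilov,EF} are axisymmetric. The rotating vortices of~\cite{DDMW} are helical, so their energy is infinite.

The oldest question on the subject concerns flows with no such symmetry. In 1875, Kelvin~\cite{Kelvin} argued that a thin vortex tube tied in a torus knot, surrounded by irrotational fluid, can rotate and translate without changing its shape. J.\,J.~Thomson~\cite{Thomson} studied these configurations formally. They exist in the local induction approximation~\cite{Kida,Keener}, and they have been examined numerically~\cite{RSB}. For the Euler equations, Enciso and Peralta-Salas~\cite{EP} proved that steady Beltrami flows can contain thin vortex tubes of any knot type. However, the vorticity of those flows fills the whole space, and their energy is necessarily infinite~\cite{Nadirashvili}. Following the counterexamples to Grad's conjecture in~\cite{GLT,Landreman}, Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP} have constructed smooth steady flows in solid tori of any knot type, which are defined only on those domains.

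Our main result shows that Kelvin's knotted vortices exist as classical solutions.

\begin{theorem}\label{T.main}
For any nontrivial torus knot $K$ and any $\Om\neq0$, there is a uniformly rotating solution of~\eqref{E.Euler} with angular velocity $\Om$ such that $u\in C^{1,1}(\RR^3)\cap L^2(\RR^3)$ and the support of $\curl u$ is a smoothly embedded solid torus of knot type~$K$.
\end{theorem}

The core of the tube is the standard curve of type $K$ on a thin torus of revolution. Its thickness can be taken arbitrarily small compared with the distance between the strands. To our knowledge, no solution of this kind with bounded vorticity was known for any nontrivial knot.

We satisfy~\eqref{E.relative} by solving
\begin{equation}\label{E.Beltrami}
\curl u=\Lambda\,(u-\xi)\,,
\end{equation}
where $\Lambda$ is a compactly supported function, which must be a first integral of $u-\xi$. We start from a planar flow with $p$ co-rotating vortices, and place its state at time $\ep s$ on the section at arclength $s$ of a ring of radius comparable to $1/\ep$. The vortices then trace out a torus knot, and~\eqref{E.Beltrami} holds in the limit $\ep\to0$.

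The obstacle is that, without symmetry, one expects the resonant level sets of $\Lambda$ to be destroyed for $\ep>0$. We therefore let $\Lambda$ be a Lipschitz devil's staircase which varies only across Diophantine invariant tori. Profiles of this type were envisaged by Grad~\cite{Grad} for plasma equilibria; see also~\cite{KH}, and~\cite{BL} for equilibria with finitely many jumps. The usual KAM theorem does not provide these tori, since the field is generated by the tori themselves and is not even $C^2$. The key observation is that the tori interact only through an integral over the whole family. After integration in the rotation number, the small divisors \emph{gain} almost one derivative (see~\eqref{E.gain}), so the interaction is a compact perturbation of the linearized KAM equations. The planar flow is constructed in Section~\ref{S.planar}, and Theorem~\ref{T.main} is proved in Section~\ref{S.flex}.

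It is natural to ask whether the planar strategy of~\cite{EFR} could be used instead. Two elementary rigidity results, proved in Section~\ref{S.rigid}, show that it cannot. The first is a form of the Taylor--Proudman principle, and it rules out gluing.

\begin{proposition}\label{P.rigid1}
Let $u\in C^2(\RR^3)$ generate a uniformly rotating solution. If $u=\xi$ on a nonempty open set $O$, then $u=\xi$ on the cylinder $O+\RR e$. In particular, $u\notin L^2(\RR^3)$.
\end{proposition}

The second shows that finite energy cannot be upgraded to compact support in Theorem~\ref{T.main}.

\begin{proposition}\label{P.rigid2}
Let $u\in C^{1,1}_c(\RR^3)$ generate a uniformly rotating solution. If the support of $\curl u$ is a smoothly embedded solid torus, then it is unknotted.
\end{proposition}

\section{Planar results}\label{S.planar}

The goal of this section is to construct a planar rotating flow with the nondegeneracy properties that we need. We fix an integer $p\geq2$ with $p\neq3$, and set $\varpi_l:=e^{2\pi il/p}$ for $0\leq l<p$.

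We identify $\RR^2$ with $\CC$ and write $\TT:=\RR/2\pi\ZZ$. A dot between vectors is the Euclidean product, and $\lan\cdot\ran$ is the mean over the angular variables. A planar map $\ga$ depending on one or two angles is \emph{symmetric} if $\ga(-\te)=\overline{\ga(\te)}$, and \emph{antisymmetric} if $\ga(-\te)=-\overline{\ga(\te)}$. Throughout, the unknown curves are symmetric and the equations take antisymmetric values.

The velocity induced by unit vorticity inside a positively oriented Jordan curve $\ga:\TT\to\CC$ is given by either of the formulas
\begin{equation}\label{E.contour}
\sv_0[\ga](y)=-\frac1{2\pi}\int_\TT\log|y-\ga|\,\ga'\,d\te\,,\qquad
\overline{\sv_0[\ga](y)}=\frac1{4\pi}\int_\TT\frac{\bar\ga-\bar y}{\ga-y}\,\ga'\,d\te\,.
\end{equation}
We set $\sv[\ga]:=\sum_l\sv_0[\varpi_l\ga]$. With $N:=-i\ga'$, a variation $\dot\ga$ of the curve changes $\sv_0[\ga]$, at a fixed point $y$ off the curve, by
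\begin{equation}\label{E.variation}
\frac i{2\pi}\nabla_y\int_\TT\log|y-\ga|\,N\cdot\dot\ga\,d\te=\frac i{2\pi}\int_\TT\frac{N\cdot\dot\ga}{\bar y-\bar\ga}\,d\te\,.
\end{equation}

We shall use two classical facts.
\begin{enumerate}
\item[(F1)] (Plemelj--Privalov, see~\cite{Musk}.) Let $\ga\in C^{j,1/2}$ be an embedding, $j\geq1$, and let $g\in C^{j',1/2}$ with $0\leq j'\leq j$. Then $y\mapsto\int_\TT g\ga'(\ga-y)^{-1}d\te$ is of class $C^{j',1/2}$ up to the boundary on each side of~$\ga$. The bounds depend only on these norms and on the bi-Lipschitz constant of~$\ga$.
\item[(F2)] (See~\cite[Chapter XI]{GGK}.) For an analytic family of Fredholm operators on an interval, the dimension of the kernel takes its minimum value outside a discrete set.
\end{enumerate}
To complexify a planar map will always mean to complexify its two real components. Then $\ga$ and~$\bar\ga$ become independent plane curves, and the second formula in~\eqref{E.contour} and its conjugate remain ordinary Cauchy integrals. So the bounds in (F1) hold on complex neighborhoods. In particular, $\ga\mapsto\sv_0[\ga]\circ\ga$ is analytic from $C^{1,1/2}$ to itself, and the one-sided limits of $\nabla\sv_0[\ga]$ along $\ga$ are analytic with values in $C^{1/2}$.

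We also need a formula for the linearized flow along a closed streamline. Let $M(\te)$ be trace-free real matrices with $M\ga'=\al\ga''$, and set $\varsigma:=M_{21}-M_{12}$ and $\nu:=N/|N|^2$. Then
\begin{equation}\label{E.frame}
(\al\pd_\te-M)(f\nu+\zeta\ga')=\al f'\nu+(\al\zeta'-bf)\ga'\,,\qquad b:=\frac{\varsigma-2\al\im(\ga''/\ga')}{|\ga'|^2}\,.
\end{equation}
Indeed, $M\eta=\frac i2\varsigma\eta+S\bar\eta$ with $S\bar\ga'=\al\ga''-\frac i2\varsigma\ga'$. As $\nu=-i/\bar\ga'$, this gives $M\nu-\al\nu'=b\ga'$.

\subsection*{Polygons of patches}
The $p$ patches of vorticity $\la$ bounded by the curves $\varpi_l\ga$ rotate with unit angular velocity, and their boundary particles circulate with frequency $\al_0$, if
\[
\cP(\ga,\la):=\al_0\ga'+i\ga-\la\,\sv[\ga]\circ\ga=0\,,\qquad\lan\ga\ran=1\,.
\]
Such polygons are well known~\cite{Turkington,HM,Garcia}. We rederive them in order to obtain the following properties.

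\begin{lemma}\label{L.patch}
For all sufficiently large $\al_0$ outside a countable set, there is a smooth solution $(\ga_*,\la_*)$ with $\la_*>0$ and $\ga_*=1+ae^{i\te}+O(a^3)$ in $C^2$, where $a>0$ tends to $0$ as $\al_0\to\infty$. Moreover:
\begin{enumerate}
\item[(i)] $d\cP(\ga_*,\la_*)$ is an isomorphism from $\{\dot\ga\in C^{1,1/2}:\lan\dot\ga\ran=0\}\times\RR$ onto $C^{1/2}$.
\item[(ii)] The function $b$ in~\eqref{E.frame}, with $\ga=\ga_*$, $\al=\al_0$ and $\varsigma=\la_*-2$, has negative mean.
\item[(iii)] Consider, for continuous $f:\TT\to\CC$ and an integer $n\geq1$, the equation
\[
inf+\pd_\te\Big(\al_0f+\frac{\la_*}{2\pi}\sum_l\varpi_l^n\int_\TT\log|\ga_*(\te)-\varpi_l\ga_*(\te')|\,f(\te')\,d\te'\Big)=0\,.
\]
Its only solutions are $f=0$ if $n\geq2$, and the multiples of $\ga_*'$ if $n=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Existence and (i).} Write $\ga=1+aw$ with $w=\sum_jc_je^{ij\te}$, where $c_j\in\RR$, $c_0=0$ and $c_1=1$. Setting $\hat\al:=\al_0/\la$ and $a\beta:=1/\la$, the equation becomes
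\begin{equation}\label{E.w}
\hat\al w'+i\beta(1+aw)-\sv_0[w]\circ w=\frac{ia}{2\pi}\sum_{l\neq0}\int\frac{dy}{1-\bar\varpi_l+a(\bar w-\bar\varpi_l\bar y)}\,,
\end{equation}
where the area integral is over the interior of $w$. For $a=0$ it is solved by $(w,\hat\al,\beta)=(e^{i\te},\frac12,0)$. The velocity inside the unit disk is $iy/2$. Hence, by~\eqref{E.variation}, the derivative in $w$ at this point acts as
\[
e^{ij\te}\mapsto\tfrac i2je^{ij\te}\quad(j\leq-1)\,,\qquad e^{ij\te}\mapsto\tfrac i2\big((j-1)e^{ij\te}+e^{i(2-j)\te}\big)\quad(j\geq2)\,.
\]
The derivatives in $\hat\al$ and $\beta$ are $ie^{i\te}$ and $i$. The full derivative is thus injective. It has index zero, as its principal part is $\frac12\pd_\te$. The implicit function theorem yields a solution which is analytic in $a$ near~$0$. By~\eqref{E.w} and (F1), $w$ is smooth, and it is analytic in $a$ with values in $C^{2,1/2}$.

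The sums $\Sigma_j:=\sum_{l\neq0}(1-\varpi_l)^{-j}$ satisfy
\[
\Sigma_1=\frac{p-1}2\,,\qquad\Sigma_2=\frac{(p-1)(5-p)}{12}\,,\qquad\Sigma_3=\frac{(p-1)(3-p)}8\,.
\]
At first order, \eqref{E.w} gives $w=e^{i\te}+O(a^2)$, so $w$ encloses an area $\pi+O(a^4)$. The right-hand side of~\eqref{E.w} is therefore $\frac i2(\Sigma_1a-\Sigma_2a^2e^{-i\te}+\Sigma_3a^3e^{-2i\te})+O(a^4)$. Matching powers of $a$, we get
\begin{equation}\label{E.expansion}
\begin{gathered}
w=e^{i\te}+\Sigma_2a^2e^{-i\te}-\tfrac12\Sigma_3a^3e^{-2i\te}+O(a^4)\,,\\
\beta=\tfrac{p-1}4a+O(a^3)\,,\qquad\hat\al=\tfrac12-\tfrac{p-1}4a^2+O(a^3)\,.
\end{gathered}
\end{equation}
For small $a>0$, the derivative of $\cP$ with respect to $(\ga,\la,\al_0)$ is onto, and its kernel is tangent to this curve of solutions. Along the curve, $\al_0=\hat\al/(a\beta)$ has nonzero derivative and tends to infinity as $a\to0$. This proves (i).

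\emph{Proof of (ii).} By Stokes' theorem, $\al_0\int|\ga_*'|^2d\te$ equals $\la_*-2$ times the area enclosed by $\ga_*$. Hence $\lan b\ran=2\al_0a^{-2}\cW(w)$, where
\[
\cW(w):=\Big\lan\frac1{|w'|^2}\Big(\frac{\sum j^2c_j^2}{\sum jc_j^2}-\im\frac{w''}{w'}\Big)\Big\ran\,.
\]
If $w'=ie^{i\te}(1+g)$, then $\im(w''/w')=1+\im(\log(1+g))'$. So the Taylor series of $\cW$ at $e^{i\te}$ begins with the quadratic form
\[
\sum(j^2-j)c_j^2+2\lan\re g\,\im g'\ran=\sum(j^3-j)c_j^2\,.
\]
This form vanishes on the ellipses $w=e^{i\te}+ce^{-i\te}$. So does $\cW$, because for them
\[
\im(w''\bar w')=1-c^2\,,\qquad\lan|w'|^{-2}\ran=\frac1{1-c^2}\,,\qquad\lan|w'|^{-4}\ran=\frac{1+c^2}{(1-c^2)^3}\,.
\]
Our curve lies within $O(a^2)$ of the circle and within $O(a^3)$ of an ellipse, so the cubic remainder is $O(a^7)$. Thus $\cW(w)=-\frac32\Sigma_3^2a^6+O(a^7)$, which is negative since $p\neq3$.

\emph{Proof of (iii).} Solutions belong to $H^1$ and have mean zero. We may therefore drop from the integral kernel all terms depending only on $\te$ or only on $\te'$. Let $j\in\{0,\dots,p-1\}$ be congruent to $n$ modulo $p$. By~\eqref{E.expansion}, the kernel $\sum_l\varpi_l^n\log|\ga_*(\te)-\varpi_l\ga_*(\te')|$ reduces to
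\[
\log|e^{i\te}-e^{i\te'}|+a^2\kappa_n\cos(\te+\te')+O(a^3)\,,
\]
where the correction to the first term is analytic in $a$ with values in $C^1(\TT^2)$, and
\[
\kappa_n=-\Sigma_2-\sum_{l\neq0}\frac{\varpi_l^n}{4\sin^2(\pi l/p)}=\frac{j(p-j)-(p-1)}2\,.
\]
After dividing the equation by $\la_*$, we obtain a family of Fredholm operators $H^1\to L^2$ on functions of mean zero. It is analytic for $a$ in an interval around $0$ which does not depend on~$n$. Up to $O(a^2)$, it is the multiplier $e^{im\te}\mapsto\frac i2(m-\operatorname{sgn}m)e^{im\te}$, whose kernel is spanned by $e^{\pm i\te}$. The Schur complement on these two modes is
\[
\frac{ia^2}4\begin{pmatrix}(n-1)(p-1)&2\kappa_n\\-2\kappa_n&(n+1)(p-1)\end{pmatrix}+O(a^3)\,.
\]
The matrix is nonzero, and its determinant $(n^2-1)(p-1)^2+4\kappa_n^2$ is positive if $n\geq2$. By (F2), for $a$ outside a countable set the kernel is trivial for all $n\geq2$ and at most one-dimensional for $n=1$. Finally, $\ga_*'$ is a solution for $n=1$, by~\eqref{E.contour} and the identity $\cP(\ga_*,\la_*)=0$.
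\end{proof}

Almost every real number is, for some $c_*>0$, a density point of the closed set
\[
\mathrm{DC}:=\big\{\al:\ |n+m\al|\geq c_*|k|^{-2}\text{ for all }k=(m,n)\in\ZZ^2\setminus\{0\}\big\}\,.
\]
We fix $c_*$ and a density point $\al_0$ for which Lemma~\ref{L.patch} holds. From now on, constants may depend on these choices.

\subsection*{Spreading the jump of the vorticity}
We now replace the boundary of the patch by a layer of curves $\Ga_r=\Ga(r,\cdot)$. Here $r\in I:=[1-\delta,1+\delta]$, and the curve $\Ga_r$ has frequency
\[
\al(r):=\al_0+1-r\,.
\]
Superposing patches in this way is the approach of~\cite{CCG}; the difference is that we prescribe the vorticity as a function of the frequency. Given a probability density $\mu$ on $I$, set $\chi(r):=\int_r^\infty\mu$ and consider the equation
\begin{equation}\label{E.layer}
\cE(\Ga,\la):=\al(r)\pd_\te\Ga+i\Ga-\sv\circ\Ga=0\,,\qquad\sv:=\la\int_I\sv[\Ga_{r'}]\,\mu(r')\,dr'\,,
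\end{equation}
with $\lan\Ga_1\ran=1$. If the curves are nested, the vorticity on $\Ga_r$ is $\la\chi(r)$. We denote by $\cZ^j$ the space of maps such that $\Ga$ and $\pd_r\Ga$ are continuous on $I\times\TT$ and the norm $\|\Ga_1\|_{C^{j,1/2}}+\sup_r\|\pd_r\Ga_r\|_{C^{j,1/2}}$ is finite.

\begin{lemma}\label{L.layer}
There is $\delta\in(0,\frac14)$ such that, for every $\mu$, Equation~\eqref{E.layer} has a solution with $\la>0$ and the following properties.
\begin{enumerate}
\item[(i)] $\Ga$ is a $C^1$ embedding into the disk $|y-1|<2a$. The curves $\Ga_r$ are strictly star-shaped about~$1$, and $N\cdot\pd_r\Ga>0$. All the $\te$-derivatives of $\Ga$ and $\pd_r\Ga$ are bounded independently of~$\mu$.
\item[(ii)] $d\cE(\Ga,\la):\cZ^1\times\RR\to\cZ^0$ is onto.
\item[(iii)] The solution depends analytically on $\mu\in L^1$, and $(\Ga_1,\la)\to(\ga_*,\la_*)$ as $\mu\,dr$ tends weakly to the Dirac mass at~$1$.
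\end{enumerate}
\end{lemma}

\begin{proof}
We take $\ga:=\Ga_1$, $\la$ and $\eta:=\pd_r\Ga$ as unknowns. The equations are $\cE|_{r=1}=0$ and
\begin{equation}\label{E.eta}
\pd_r\cE=\al(r)\pd_\te\eta+i\eta-(\nabla\sv\circ\Ga)\eta-\pd_\te\Ga=0\,.
\end{equation}
Below, $o(1)$ refers to the limit $\delta\to0$ and is uniform in $\mu$.

Let $M^-$ and $M^+$ be the inner and outer limits of $\la_*\nabla\sv[\ga_*]-i$ along $\ga_*$, and set
\[
\cN_r:=\al_0\pd_\te-\chi(r)M^--(1-\chi(r))M^+\,.
\]
This operator has the form~\eqref{E.frame} with $\varsigma=\la_*\chi(r)-2\leq\la_*-2$. By Lemma~\ref{L.patch}(ii), $\lan b\ran$ is negative and bounded away from zero. For symmetric $\eta=f\nu+\zeta\ga_*'$, the function $f$ is even and $\zeta$ is odd. It follows that $\cN_r:C^{1,1/2}\to C^{1/2}$ is uniformly invertible: the normal component determines $f-\lan f\ran$, and the tangential component determines $\lan f\ran$ and $\zeta$. The function $\eta_*:=\cN_r^{-1}\ga_*'$ is uniformly smooth in $\te$, and $N\cdot\eta_*=-1/\lan b\ran$ is positive and bounded away from zero.

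Consider a small complex ball, of radius independent of $\delta$ and $\mu$, centered at $(\ga_*,\la_*,\eta_*)$. If $\delta$ is small, then on this ball $\Ga$ and $\bar\Ga$ are uniformly bi-Lipschitz and parametrize nested curves. For $r\neq r'$, the curve $\Ga_r$ lies on one side of $\Ga_{r'}$. By (F1), $\cE$ is holomorphic and uniformly bounded on the ball, with values in $\cZ^0$.

The difference
\begin{equation}\label{E.first}
\cE|_{r=1}-\cP(\ga,\la)=\la\int_I\big(\sv[\ga]-\sv[\Ga_{r'}]\big)\circ\ga\;\mu(r')\,dr'
\end{equation}
has an integrand which is bounded in $C^{1,1/2}$. The integrand tends to zero uniformly as $r'\to1$, because the second kernel in~\eqref{E.contour} is bounded. So~\eqref{E.first} is $o(1)$ in $C^{1/2}$ on the ball, and so is its derivative at the center, by Cauchy's estimate.

At the center of the ball, the curves are uniformly smooth. By (F1) and interpolation, $\la_*\nabla\sv[\Ga_{r'}]\circ\Ga_r-i$ equals $M^-+o(1)$ in $C^{1/2}$ if $r<r'$, and $M^++o(1)$ if $r>r'$. Hence~\eqref{E.eta} holds there up to $o(1)$. A unit variation of $\eta$ changes each curve $\Ga_r$ by $O(\delta)$ in $C^{1,1/2}$. By~\eqref{E.variation} and (F1), it changes $\nabla\sv[\Ga_{r'}]\circ\Ga_r$ by $O(\delta)$ in $C^{1/2}$. The derivative of the system with respect to $((\ga,\la),\eta)$ at the center is therefore
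\[
\begin{pmatrix}d\cP+o(1)&o(1)\\O(1)&\cN_r+o(1)\end{pmatrix},
\]
which is uniformly invertible.

For small $\delta$, the contraction principle now gives a solution at distance $o(1)$ from the center. It is unique in a ball of fixed radius, and the derivative there is invertible. This proves (ii) and the geometric part of (i). As $\cE$ is affine in $\mu$, the implicit function theorem gives the analytic dependence. If $\mu$ concentrates at $1$, then~\eqref{E.first} shows that $\cP(\ga,\la)\to0$, so $(\ga,\la)\to(\ga_*,\la_*)$ by Lemma~\ref{L.patch}(i).

Finally, if the curves $\Ga_r$ are bounded in $C^{j,1/2}$, then so is $\sv\circ\Ga_r$ by (F1), and~\eqref{E.layer} bounds them in $C^{j+1,1/2}$. They are thus uniformly smooth, and by~\eqref{E.eta} so is $\eta$.
\end{proof}

We fix this $\delta$. The perturbations of time frequency $n$ of these flows are governed by the operators
\begin{gather*}
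L_nf:=inf+\pd_\te\big(\al(r)f+\cG_nf\big)\,,\\
\cG_nf(r,\te):=\frac\la{2\pi}\sum_l\varpi_l^n\iint\log|\Ga(r,\te)-\varpi_l\Ga(r',\te')|\,f(r',\te')\,\mu(r')\,dr'd\te'\,.
\end{gather*}

\begin{lemma}\label{L.Cantor}
There is a bounded probability density $\mu$, whose support $\cC$ is contained in the set $\{|r-1|\leq\delta/2:\al(r)\in\mathrm{DC}\}$, such that the kernel of $L_n$ in $C(\cC\times\TT)$ is trivial for $n\geq2$ and at most one-dimensional for $n=1$.
\end{lemma}

\begin{proof}
Let $\cC$ be the support of the Lebesgue measure restricted to the set in the statement. By the choice of $\al_0$, we have $1\in\cC$. For $t>0$, let $\mu_t$ be the probability density proportional to $e^{-t(r-1)^2}\mathbf 1_\cC$. It concentrates at $1$ as $t\to\infty$.

Fix $n\geq1$. Since $\al(r)$ is irrational on the compact set $\cC$, the operator $(in+\al\pd_\te)^{-1}\pd_\te$ is bounded on $C(\cC\times\TT)$. The equation $L_nf=0$ reads
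\begin{equation}\label{E.kernel}
f+(in+\al\pd_\te)^{-1}\pd_\te\,\cG_nf=0\,.
\end{equation}
Logarithmic single layer potentials with bounded densities are uniformly H\"older continuous. So $\cG_n$ maps the unit ball into a compact set which does not depend on $t$. It is also analytic in $t$, by Lemma~\ref{L.layer}(iii). In view of (F2), and since there are countably many $n$, it suffices to prove the assertion for fixed $n$ and large $t$.

Suppose that it fails along a sequence $t\to\infty$. Then there are solutions $f_t$ of norm one, and if $n=1$ we can take $f_t(1,\cdot)$ orthogonal to $\ga_*'$. By~\eqref{E.kernel}, a subsequence converges uniformly to some $f\neq0$. By Lemma~\ref{L.layer}, $f(1,\cdot)$ solves the equation in Lemma~\ref{L.patch}(iii), so it vanishes. But then $\cG_nf_t\to0$ uniformly, and~\eqref{E.kernel} gives $f=0$, a contradiction.
\end{proof}

\section{Flexibility results}\label{S.flex}

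We now lift the planar flow to $\RR^3$ and prove Theorem~\ref{T.main}. Let $\mu$ and $\cC$ be as in Lemma~\ref{L.Cantor}, and let $(\Ga,\la_0)$ be the corresponding solution of~\eqref{E.layer}. We write $z=re^{i\te}$ and set $\Ga_r:=1+\frac r{1-\delta}(\Ga_{1-\delta}-1)$ for $r\leq1-\delta$. Then $\Ga$ is a bi-Lipschitz embedding of the disk $|z|\leq1+\delta$, and the images of the maps $\varpi_l\Ga$ are disjoint.

\subsection*{Setting of the problem}
Let $\cM:=\{|z|\leq1+\delta\}\times\TT$, with points $(z,\tau)$ and angles $\vt:=(\te,\tau)$. We use the spaces
\[
\cX^s:=\big\{X\in C^s(\TT^2;\mathrm{Lip}[0,1+\delta]):X|_{r=0}\text{ does not depend on }\te\big\}\,,\quad\cY^s:=C^s(\TT^2;\mathrm{Lip}(\cC))\,,
\]
and denote both norms by $\|\cdot\|_s$. The elements of $\cX^1$ are Lipschitz on $\cM$. The unknown is $Z=(X,\la,W)$, where $X:\cM\to\RR^2$ and $\la,W\in\RR$, and we put $\|Z\|_s:=\|X\|_s+|\la|+|W|$. It will be close to
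\[
Z_0:=(X_0,\la_0,0)\,,\qquad X_0(z,\tau):=e^{i\tau}\Ga(z)\,.
\]

Fix an integer $q\geq1$. For small $\ep>0$, set $R:=q/(p\ep)$ and introduce the coordinates
\[
\Phi(y,\sigma):=\Big((R+y_1)\cos\frac\sigma R-R,\ y_2,\ (R+y_1)\sin\frac\sigma R\Big)\,.
\]
The volume element is $h\,dy\,d\sigma$, with $h:=1+y_1/R$. We write vectors in the orthonormal frame $(\pd_{y_1}\Phi,\pd_{y_2}\Phi,h^{-1}\pd_\sigma\Phi)$, and denote by $Q_\sigma$ the rotation matrix with these columns. The Killing field
\[
\xi:=-\ep^{-1}h\,e_3-We_2
\]
generates a screw motion about the line $\{x_1=-R,\ x_3=0\}$, with angular speed $p/q$.

Given $X$, consider the nested tubes
\[
\cD_r:=\big\{\Phi\big(X(z,\ep\sigma+2\pi l/p),\sigma\big):\ |z|\leq r,\ \sigma\in\RR,\ 0\leq l<p\big\}\,.
\]
They close up because $2\pi R\ep=2\pi q/p$. The function $\widetilde\chi:=\int\mathbf 1_{\cD_r}\,\mu(r)\,dr$ is Lipschitz, and it equals $\chi(r)$ on $\pd\cD_r$. With $G(x):=1/(4\pi|x|)$, we define a divergence-free field $u$ by the linear equation
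\begin{equation}\label{E.u}
u=\curl G*\big(\ep\la\widetilde\chi\,(u-\xi)\big)\,.
\end{equation}
We also allow $\ep=0$. In that case $R=\infty$, $\Phi(y,\sigma)=(y,\sigma)$ and $\ep\xi=-e_3$, so $u$ is the planar field with vorticity $\la\widetilde\chi$.

Let $U(z,\tau)$ be the components of $u$ at the points $\Phi(X(z,\tau),\sigma)$ with $\ep\sigma\equiv\tau$ modulo $2\pi/p$. When $\ep=0$, the angle $\tau$ is just a parameter. Then~\eqref{E.u} becomes
\begin{equation}\label{E.U}
U=\la\,\cB[\Theta H]\,,\qquad H:=he_3+\ep(U+We_2)\,,\qquad\Theta:=\chi\,h\det\nabla_zX\,,
\end{equation}
where
\begin{gather*}
\cB g(z,\tau):=\sum_l\int_{-\pi R}^{\pi R}\int\nabla G(\Xi)\times Q_\sigma g(z',\tau')\,dz'\,d\sigma\,,\\
\tau':=\tau+\ep\sigma+2\pi l/p\,,\qquad\Xi:=\Phi(X(z,\tau),0)-\Phi(X(z',\tau'),\sigma)\,.
\end{gather*}
We shall see that $\cB$ is uniformly bounded on $L^\infty$, so~\eqref{E.U} has a unique solution for small $\ep$. By elliptic regularity, $u\in C^1(\RR^3)$.

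Using $\tau=\ep\sigma$ as time, the integral curves of $u-\xi$ solve $dy/d\tau=V$, where
\[
V:=\frac h\varrho\,(U_1,\,U_2+W)\,,\qquad\varrho:=h+\ep U_3\,.
\]
Regarded as functions of $(y,\tau)$, these quantities satisfy
\begin{equation}\label{E.continuity}
\pd_\tau\varrho+\Div_y(\varrho V)=0\,,
\end{equation}
because $u-\xi$ is divergence-free. The equation that we shall solve is
\begin{equation}\label{E.F}
F(Z):=(DX-V)\big|_{\cC\times\TT^2}=0\,,\qquad D:=\pd_\tau+\al(r)\pd_\te\,.
\end{equation}
It implies that $u-\xi$ is tangent to $\pd\cD_r$ for all $r\in\cC$. Then $\widetilde\chi(u-\xi)$ is divergence-free, and~\eqref{E.u} gives~\eqref{E.Beltrami} with $\Lambda=\ep\la\widetilde\chi$. By~\eqref{E.layer}, $F(Z_0)=0$ when $\ep=0$.

If $X$ is symmetric, the rotation $x\mapsto(x_1,-x_2,-x_3)$ preserves $\widetilde\chi$ and reverses $\xi$. By uniqueness it reverses $u$, so $F(Z)$ is antisymmetric.

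\subsection*{Estimates for the Biot--Savart integral}
All our constructions commute with the translations $\tr_y$, $y\in\TT^2$, of the angles $\vt$. These act on functions and, by conjugation, on operators. This symmetry reduces the tame estimates to bounds in a single norm.

\begin{definition}
A family of maps $A_\ep(Z)$, defined for small $\ep\geq0$ and taking values in a Banach space $E$ of functions or operators, is \emph{regular} if, on some complex ball of $\cX^{s_0}\times\CC^2$ centered at~$Z_0$:
\begin{enumerate}
\item the maps $A_\ep$ are holomorphic and uniformly bounded;
\item $A_\ep\to A_0$ uniformly as $\ep\to0$;
\item $A_\ep(\tr_yZ)=\tr_yA_\ep(Z)$ whenever $Z$ and $\tr_yZ$ lie in the ball.
\end{enumerate}
\end{definition}

For such a family, each derivative of $\tr_yA_\ep(Z)$ at $y=0$ is a sum of terms of the form $d^jA_\ep(Z)[\pd_\vt^{\beta_1}X,\dots,\pd_\vt^{\beta_j}X]$. Hence the angular derivatives of a regular family are regular, with a larger $s_0$. Moreover, Cauchy's estimates and interpolation give, on a smaller ball which does not depend on $s$,
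\begin{equation}\label{E.tame}
\|y\mapsto\tr_yA_\ep(Z)\|_{C^s(\TT^2;E)}\leq C_s\|Z\|_{s+s_0}\qquad\text{for all }s\geq0\,.
\end{equation}
We shall increase $s_0$ and shrink the ball finitely many times without further mention.

The densities to which we apply $\cB$ vanish for $r>1+\delta/2$. Let $L^\infty_s:=C^s(\TT^2;L^\infty(dr))$. Let $\bL$ be the space of continuous functions on $\cM$ that are Lipschitz in $r\in I$, uniformly in $\vt$. A family which is regular in $\bL$ is then regular in every $\cY^s$. Lastly, let $\bB$ be the space of functions $f=\sum_kf_k(r)e^{ik\cdot\vt}$ supported on $\cC\times\TT^2$ with
\[
\|f\|_\bB:=\sum_k(1+|k|)^{1/4}\|f_k\|_{L^1(\cC)}<\infty\,.
\]

\begin{lemma}\label{L.BS}
The operator $\cB:L^\infty\to C(\cM)$ is holomorphic in $X$ and bounded uniformly in $\ep$. It is regular both as an operator $L^\infty_2\to\bL$ and as an operator $\bB\to C(\cM)$.
\end{lemma}

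\begin{proof}
We extend $G$ to complex arguments by $|x|=(x\cdot x)^{1/2}$. Using primes for the values at $(z',\tau')$, we have
\[
\Xi\cdot\Xi=(X-X')\cdot(X-X')+hh'\Big(2R\sin\frac\sigma{2R}\Big)^2\,.
\]
Let $X$ be in a small complex ball of $\cX^3$ around $X_0$, and let $\ep$ be small. Then both $\re(\Xi\cdot\Xi)$ and $\sum_j|\Xi_j|^2$ are comparable to $|z-z'|^2+\sigma^2+\mathbf 1_{l\neq0}$. So the kernel is holomorphic in $X$, and
\[
|\nabla G(\Xi)|\leq C\big(|z-z'|^2+\sigma^2\big)^{-1}\,.
\]
The right-hand side is integrable in $(z',\sigma)$, which proves the first assertion.

Now write $\cB g=\int\cB_{r'}[g(r',\cdot)]\,r'dr'$, where $\cB_{r'}$ is the integral in $(\te',\sigma)$. The part $r'\leq\frac12$ is nonsingular for $r\in I$, so let $r'\geq\frac12$. We claim that, for $g\in C^1(\TT^2)$ and $r\neq r'$,
\begin{equation}\label{E.sheet}
|\cB_{r'}g|\leq C\ell\,\|g\|_{C^0}\,,\qquad|\pd_r\cB_{r'}g|\leq C\ell\,\|g\|_{C^1}\,,\qquad\ell:=1+\big|\log|r-r'|\big|\,.
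\end{equation}
The first bound follows from the kernel estimate. For the second, note that $\pd_r$ replaces $\nabla G$ by $(\pd_rX\cdot\nabla)\nabla G$. Let $\bN:=\pd_{\te'}\Xi\times\pd_\sigma\Xi$ and $T_{ij}:=\bN_i\pd_j-\bN_j\pd_i$. As $G$ is harmonic,
\[
(\bN\cdot\bN)\,\pd_j\pd_kG=\sum_i\big(\bN_i\,T_{ij}\pd_kG+\bN_j\,T_{ik}\pd_iG\big)\,.
\]
Here $\bN\cdot\bN$ is bounded away from zero. On functions of $\Xi$, each $T_{ij}$ is a combination of $\pd_{\te'}$ and~$\pd_\sigma$ with coefficients bounded in $C^1$. Integrating by parts, with boundary terms of size $O(R^{-2})$, we reduce the second bound in~\eqref{E.sheet} to the first.

Let $K\geq2/\delta$. If $|r-r'|<1/K$, we integrate the second bound starting from $r'\pm1/K$. In this way we find, for all $r\neq r'$,
\begin{equation}\label{E.log}
|\cB_{r'}g|\leq C\log K\,\big(\|g\|_{C^0}+K^{-1}\|g\|_{C^1}\big)\,.
\end{equation}
In particular $|\cB_{r'}e^{ik\cdot\vt}|\leq C\log(2+|k|)$, which gives the bound on $\bB$. Also, for $r_1<r_2$,
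\[
\big|\cB_{r'}g(r_2,\vt)-\cB_{r'}g(r_1,\vt)\big|\leq C\|g\|_{C^1}\Big(\mathbf 1_{[r_1,r_2]}(r')+\int_{r_1}^{r_2}\ell\,dr\Big)\,.
\]
Integrating in $r'$, we obtain the bound $L^\infty_2\to\bL$. These bounds and pointwise holomorphy imply holomorphy in the operator norms.

It remains to compare with $\ep=0$. The region $|\sigma|>\ep^{-1/2}$ contributes $O(\ep^{1/2})$ to all the integrals above. On its complement, $\Xi$ differs from its value at $\ep=0$ by $O(\ep^{1/2}|\sigma|)$, while $\tau'$ and $Q_\sigma$ differ from theirs by $O(\ep^{1/2})$. So the difference of the operators satisfies the same estimates, with an extra factor $\ep^{1/2}$ and one more angular derivative on $g$. This proves the convergence on $L^\infty_2$. The convergence on $\bB$ follows because
\[
\sup_k\,(1+|k|)^{-1/4}\min\big\{\log(2+|k|),\ \ep^{1/2}(1+|k|)^2\big\}\to0\,.\qedhere
\]
\end{proof}

\subsection*{The linearized equation}
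As is customary in KAM theory~\cite{Zehnder,LGJV}, we linearize in a frame adapted to the tori. On $\cC\times\TT^2$ we now set $N:=-i\pd_\te X$ and $\nu:=N/(\varrho|N|^2)$. We describe a variation $\dot Z=(\dot X,\dot\la,\dot W)$ by
\[
\dot X=f\nu+\zeta\,\pd_\te X\,,\qquad\kappa:=(\dot\la,\dot W)\,.
\]

\begin{lemma}\label{L.linear}
The map $F$ is regular with values in $\cY^0$. For real $Z$ near $Z_0$,
\begin{equation}\label{E.dF}
dF(Z)\dot Z=\big(Df-\cK_1(f,\kappa)\big)\nu+\big(D\zeta-bf-\cK_2(f,\kappa)\big)\pd_\te X+\mathrm{Err}\,,
\end{equation}
where $\|\mathrm{Err}\|_0\leq C\|F(Z)\|_1(\|f\|_0+\|\zeta\|_0)$. The function $b$ is regular in $\cY^0$. The operator $\cK=(\cK_1,\cK_2)$ is regular both from $L^\infty_5\times\CC^2$ to $\cY^0$ and from $\bB\times\CC^2$ to $C(\cC\times\TT^2)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L.BS} and a Neumann series, $U$ is regular in $C(\cM)$, and hence in $L^\infty_2$. Inserting this in~\eqref{E.U}, we see that $U$ is regular in $\bL$. So $F$ is regular.

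Next we compute the variation of $u$ at fixed points of $\RR^3$, and denote its pull-back to $\cM$ by~$U^E$. The difference quotients of $\widetilde\chi$ are bounded. By the transport theorem, applied to each $\cD_r$, they converge weakly to the measure $\mu\,h\,(N\cdot\dot X)\,dr\,d\te\,d\sigma$. The Biot--Savart integral turns this into uniform convergence, so
\begin{equation}\label{E.UE}
U^E=\cB\Big[\frac{\la\mu hf}{r\varrho}\,H+\Theta\big(\dot\la H+\ep\la\dot We_2+\ep\la U^E\big)\Big]\,.
\end{equation}
The corresponding variation of $V$ is
\[
V^E=\frac h\varrho\,(U^E_1,\,U^E_2+\dot W)-\frac{\ep U^E_3}\varrho\,V=:\cK_1\nu+\cK_2\,\pd_\te X\,.
\]
These formulas define $\cK$ for complex $Z$ as well. Its mapping properties follow from~\eqref{E.UE} and Lemma~\ref{L.BS}, by the argument used for $U$.

Since $u\in C^1$, the chain rule gives $dU\,\dot Z=(\nabla_yU)\dot X+U^E$. Here $\nabla_y$ is the derivative in the physical variable $y$, evaluated at $X$. Taking $\dot X$ constant, we infer that
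\begin{equation}\label{E.gradU}
\nabla_yU\quad\text{extends to a regular family in }\bL\,.
\end{equation}
Thus $A:=\nabla_yV$ and $\nabla_y\varrho$ are regular, and $dF\,\dot Z=(D-A)\dot X-V^E$.

Differentiating~\eqref{E.F} in $\te$, we get $(D-A)\pd_\te X=\pd_\te F$. Define the regular functions $b$ and $b'$ by
\[
(D-A)\nu=b'\nu-b\,\pd_\te X\,.
\]
By~\eqref{E.continuity}, $D\varrho=-\varrho\operatorname{tr}A+\nabla_y\varrho\cdot F$. Applying $D$ to the identity $\varrho\det(\nu,\pd_\te X)=1$, we then obtain
\[
b'=-\varrho^{-1}\nabla_y\varrho\cdot F-\varrho\det(\nu,\pd_\te F)\,.
\]
This proves~\eqref{E.dF}, with $\mathrm{Err}=b'f\nu+\zeta\,\pd_\te F$.
\end{proof}

The next lemma is the heart of the proof. In it, \emph{smooth} means that all the norms $\|\cdot\|_s$ are finite.

\begin{lemma}\label{L.inverse}
There are an integer $d\geq s_0$ and $\delta_1>0$ with the following property. Let $0\leq\ep\leq\delta_1$, and let $Z$ be real, smooth and symmetric, with $\|Z-Z_0\|_d\leq\delta_1$. For each smooth antisymmetric $g:\cC\times\TT^2\to\RR^2$ there is a smooth symmetric $\dot Z$ such that, for all $s\geq0$,
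\[
\|\dot Z\|_s\leq C_s\big(\|g\|_{s+d}+\|Z\|_{s+d}\|g\|_d\big)\,,\qquad\|dF(Z)\dot Z-g\|_0\leq C\|F(Z)\|_d\|g\|_d\,.
\]
\end{lemma}

\begin{proof}
Write $g=g_1\nu+g_2\,\pd_\te X$, so that $g_1$ is odd and $g_2$ is even in $\vt$. By Lemma~\ref{L.linear}, it suffices to find $\kappa$, an even $f$ and an odd $\zeta$, with tame bounds, such that
\begin{equation}\label{E.system}
Df-\cK_1(f,\kappa)=g_1\,,\qquad D\zeta-bf-\cK_2(f,\kappa)=g_2\,.
\end{equation}
Indeed, we can then extend $\dot X$ from $\cC$ to $[0,1+\delta]$ so that it is affine in $r$ on each gap and vanishes for $r\leq\frac12$ and for $r=1+\delta$. Note that, by symmetry, $\cK_1(f,\kappa)$ is odd, while $\cK_2(f,\kappa)$ and $b$ are even.

\smallskip
\emph{Step 1: The gain of derivatives.} Let $D^{-1}$ be the multiplier that equals $-i(n+m\al(r))^{-1}$ for $k=(m,n)\neq0$ and vanishes for $k=0$. On $\cC$ it is bounded by $C|k|^2$, with Lipschitz constant at most $C|k|^5$. So $D^{-1}$ maps $\cY^{s+8}$ to $\cY^s$. In contrast,
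\begin{equation}\label{E.gain}
\int_\cC\frac{dr}{|n+m\al(r)|}\leq C\,\frac{\log(2+|k|)}{|k|}\,.
\end{equation}
This is clear if $|n|\geq2|m|\max\al$. Otherwise $|m|$ is comparable to $|k|$, and the integral is at most $|m|^{-1}\int dy/|y|$ over the set $c_*|k|^{-2}\leq|y|\leq C|k|$.

Let $\bA^s$ be the space of functions $\psi=\sum_k\psi_k(r)e^{ik\cdot\vt}$ with norm $\sum_k(1+|k|)^s\|\psi_k\|_{C(\cC)}$. We look for $f$ in the form
\[
f=\cJ\psi:=\lan\psi\ran+D^{-1}\psi\,.
\]
By~\eqref{E.gain}, the norm of $\cJ(\psi_ke^{ik\cdot\vt})$ in $\bB$ is at most $C(1+|k|)^{-1/2}\|\psi_k\|_{C(\cC)}$. We apply~\eqref{E.tame} to $\cK$ as an operator on $\bB$. It shows that the Fourier coefficient of index $k'$ of $\cK(\cJ(\psi_ke^{ik\cdot\vt}),0)$ is bounded in $C(\cC)$ by
\begin{equation}\label{E.matrix}
C_s\|Z\|_{s+s_0}\,(1+|k'-k|)^{-s}\,(1+|k|)^{-1/2}\,\|\psi_k\|_{C(\cC)}\,.
\end{equation}
Summing in $k$ and $k'$, we get, for all real $s\geq0$,
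\begin{equation}\label{E.smoothing}
\|\cK(\cJ\psi,\kappa)\|_{\bA^s}\leq C_s\Big(\|\psi\|_{\bA^{s-1/2}}+\|Z\|_{\lceil s\rceil+s_0+3}\big(\|\psi\|_{\bA^0}+|\kappa|\big)\Big)\,.
\end{equation}

Let $\bA$ be the space of real $\psi\in\bA^0$ such that $\psi-\lan\psi\ran$ is odd, and define $\cT:\bA\times\RR^2\to\bA$ by
\[
\cT(\psi,\kappa):=\psi-\lan\psi\ran-\cK_1(\cJ\psi,\kappa)-\big\lan b\,\cJ\psi+\cK_2(\cJ\psi,\kappa)\big\ran\,.
\]
The first equation in~\eqref{E.system} and the mean of the second are together equivalent to
\begin{equation}\label{E.T}
\cT(\psi,\kappa)=g_1+\lan g_2\ran\,.
\end{equation}
The term $\lan b\,\cJ\psi\ran$ is bounded by $C\|b\|_2\|\psi\|_{\bA^0}$. As $b$ and $\cK$ are regular, $\cT$ converges in the operator norm to its value $\cT_*$ at $(\ep,Z)=(0,Z_0)$ when $\ep+\|Z-Z_0\|_d\to0$, provided that $d$ is large.

\smallskip
\emph{Step 2: $\cT_*$ has closed range.} Let $(\ep,Z)=(0,Z_0)$. Differentiating~\eqref{E.layer} in $r$, we obtain $(D-A)\pd_rX_0=\pd_\te X_0$. In the frame $(\nu,\pd_\te X_0)$, this says that $N\cdot\pd_rX_0$ depends only on $r$ and that $\lan b\ran\,N\cdot\pd_rX_0=-1$. Hence $\lan b\ran$ does not vanish on $\cC$, and the triangular operator $\psi\mapsto\psi-\lan\psi\ran-\lan b\,\cJ\psi\ran$ is invertible.

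The operator $\cK(\cJ\psi,\kappa)$ is compact. Indeed, its restriction to finitely many Fourier modes is bounded into $\cY^3$, which embeds compactly in $\bA^0$. By~\eqref{E.matrix}, its restriction to the modes $|k|>K$ has norm $O(K^{-1/2})$. Therefore $\cT_*$ is Fredholm.

\smallskip
\emph{Step 3: $\cT_*$ is onto.} It suffices to show that the range is dense. The operator $\cT_*(\cdot,0)$ commutes with translations in $\tau$, so we treat each frequency $n\geq0$ in $\tau$ separately.

Let $n\geq1$. By~\eqref{E.variation}, $\cT_*(\cdot,0)$ acts on the complex-valued functions $\psi(r,\te)e^{in\tau}$ as $L_nD^{-1}$, which is the identity plus a compact operator. By~\eqref{E.smoothing}, an element $\psi$ of its kernel lies in every $\bA^s$, so $D^{-1}\psi$ is continuous. Lemma~\ref{L.Cantor} then shows that $L_nD^{-1}$ is invertible if $n\geq2$, and that its range has codimension at most one if $n=1$.

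The missing direction for $n=1$ is supplied by $\dot W$, which contributes $\dot W\re(e^{i\tau}\pd_\te\Ga)$ to $\cT_*$. To see this, use the Hermitian product of $L^2(\mu\,dr\,d\te)$, for which $\al+\cG_1$ is self-adjoint. By~\eqref{E.contour} and~\eqref{E.layer}, $(\al+\cG_1)\pd_\te\Ga=-i\Ga$. Hence
\[
(L_1f,\Ga)=i(f,\Ga)-\big(f,(\al+\cG_1)\pd_\te\Ga\big)=0\,.
\]
On the other hand, $(\pd_\te\Ga,\Ga)$ is $2i$ times the mean area enclosed by the curves $\Ga_r$. So $\pd_\te\Ga$ is not in the range of $L_1D^{-1}$. Thus, for each $n\geq1$, we can solve the equation with some $\dot W\in\CC$. The conjugate-linear involution $\psi(r,\te)\mapsto-\overline{\psi(r,-\te)}$ commutes with $L_nD^{-1}$, and it fixes $\pd_\te\Ga$ and the data coming from $\bA$. Averaging over it, we obtain a solution with $\psi\in\bA$ and $\dot W\in\RR$.

Let $n=0$. We may take $g_1(r,\te)$ and $g_2(r)$ to be restrictions of smooth functions on $I\times\TT$, since these are dense. At $\ep=0$ we have $F(e^{i\tau}\Ga,\la,0)=e^{i\tau}\cE(\Ga,\la)$ on $\cC\times\TT^2$. So Lemma~\ref{L.layer}(ii) provides a solution of~\eqref{E.system} with $\dot X=e^{i\tau}\dot\Ga$ and $\dot W=0$. By~\eqref{E.variation} and (F1), the linearization of~\eqref{E.layer} shows that $\pd_\te\dot\Ga$ is as regular in $\te$ as $\dot\Ga$. Hence $\dot\Ga$ is uniformly smooth in $\te$, and $\psi:=Df+\lan f\ran$ is an element of $\bA$ that solves~\eqref{E.T}.

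\smallskip
\emph{Step 4: Tame estimates.} Surjectivity is stable under small perturbations. So, if $\delta_1$ is small, \eqref{E.T} has a solution with $\|\psi\|_{\bA^0}+|\kappa|\leq C\|g\|_3$, and $\lan b\ran$ stays away from zero. We have
\begin{equation}\label{E.boot}
\psi-\lan\psi\ran=g_1+\cK_1(f,\kappa)\,,\qquad\lan b\ran\lan\psi\ran=-\big\lan g_2+b\,D^{-1}\psi+\cK_2(f,\kappa)\big\ran\,.
\end{equation}
By the first identity and~\eqref{E.smoothing}, $\psi$ belongs to every $\bA^s$. Absorbing the term $\|\psi\|_{\bA^{s-1/2}}$ by interpolation, we get a tame bound for $\psi$ in $\bA^s$, and thus for $f$ in $L^\infty_s$.

It remains to recover the Lipschitz dependence on $r$. We apply~\eqref{E.tame} to $\cK:L^\infty_5\times\CC^2\to\cY^0$ and use Leibniz's rule. This gives a tame bound for $\cK(f,\kappa)$ in $\cY^s$. The identities~\eqref{E.boot} then give tame bounds in $\cY^s$ for $\psi-\lan\psi\ran$, for $\lan\psi\ran$, and hence for $f$. Finally, we set $\zeta:=D^{-1}(g_2+bf+\cK_2(f,\kappa))$. Each of these steps loses a fixed number of derivatives, so the lemma holds for $d$ large enough.
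\end{proof}

We are ready to prove the main result. The Nash--Moser iteration below is modeled on~\cite{SR}.

\begin{proof}[Proof of Theorem~\ref{T.main}]
Up to a reflection, $K$ is the $(p,q)$ torus knot for some coprime $p,q\geq2$. Exchanging $p$ and $q$ does not change the knot, so we may assume that $p\neq3$.

Let $S_t$ be the mollification of $X$ in $\vt$ at scale $1/t$ with an even kernel. It satisfies $\|S_t\dot Z\|_{s+j}\leq C_{s,j}t^j\|\dot Z\|_s$ and $\|\dot Z-S_t\dot Z\|_s\leq C_st^{-1}\|\dot Z\|_{s+1}$. Take $t_0\geq2$ and $t_{j+1}:=t_j^{3/2}$. Starting from $Z_0$, define
\[
Z_{j+1}:=Z_j+S_{t_j}\dot Z_j\,,
\]
where $\dot Z_j$ is given by Lemma~\ref{L.inverse} with $Z=Z_j$ and $g=-F(Z_j)$. We claim that, if $t_0$ is large and then $\ep$ is small,
\begin{equation}\label{E.induction}
\|F(Z_j)\|_0\leq t_j^{-1}\,,\qquad\|Z_j-Z_0\|_{2d}\leq\delta_1\qquad\text{for all }j\geq0\,.
\end{equation}
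This holds for $j=0$ because $\|F(Z_0)\|_0\to0$ as $\ep\to0$.

Assume that~\eqref{E.induction} holds up to the index $j$. The constants below do not depend on $j$, $t_0$ or $\ep$. By~\eqref{E.tame} and Lemma~\ref{L.inverse},
\[
\|F(Z_j)\|_s+\|\dot Z_j\|_s\leq C_s\|Z_j\|_{s+2d}\,.
\]
So $\|Z_{j+1}\|_s\leq C_st_j^{2d}\|Z_j\|_s$ for $s\geq2d$. At each step, the quantity $t_j^{-5d}\|Z_j\|_s$ is thus multiplied by at most $C_st_j^{-d/2}$, and therefore $\|Z_j\|_s\leq C_st_j^{5d}$. The exponent here does not depend on $s$. We interpolate these bounds first with~\eqref{E.induction}, and then with $\|\dot Z_j\|_0\leq C\|F(Z_j)\|_d$. This yields
\begin{equation}\label{E.decay}
\|F(Z_j)\|_s\leq C_st_j^{-9/10}\,,\qquad\|\dot Z_j\|_s\leq C_st_j^{-4/5}\qquad\text{for all }s\geq0\,.
\end{equation}
By Taylor's formula and Lemma~\ref{L.inverse},
\[
\|F(Z_{j+1})\|_0\leq C\big(\|F(Z_j)\|_d^2+\|\dot Z_j-S_{t_j}\dot Z_j\|_d+\|\dot Z_j\|_d^2\big)\leq Ct_j^{-8/5}\,.
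\]
Moreover, $\|Z_{j+1}-Z_0\|_{2d}\leq Ct_0^{-4/5}$. This closes the induction if $t_0$ is large. By~\eqref{E.decay}, the sequence $Z_j$ converges to a smooth solution $Z$ of~\eqref{E.F}, which is as close to $Z_0$ as we wish.

For $\ep>0$, the associated field $u$ solves~\eqref{E.Beltrami} with $\Lambda=\ep\la\widetilde\chi$, so it generates a uniformly rotating solution. Its vorticity is Lipschitz and compactly supported, and so $u\in L^2(\RR^3)$. By~\eqref{E.gradU} and the regularity of $\pd_\tau U$, the gradient $\nabla u$ is Lipschitz on the region $r\in I$, which is a neighborhood of $\supp\nabla\Lambda$. Away from $\supp\nabla\Lambda$, the field $u$ is smooth by elliptic regularity. Hence $u\in C^{1,1}(\RR^3)$.

Let $r_+:=\max\cC$. We have $\chi(r)>0$ exactly when $r<r_+$, and $u-\xi$ does not vanish on the tube because $\varrho$ is close to $1$. Therefore $\supp\curl u=\cD_{r_+}$. The boundary of this set is smooth, and its meridional sections consist of $p$ disjoint disks which are star-shaped about the points $\varpi_le^{i\ep\sigma}$. So $\cD_{r_+}$ is a tubular neighborhood, of radius about $a$, of the curve
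\[
\tau\mapsto\Phi(e^{i\tau},\tau/\ep)\,,\qquad\tau\in\RR/2\pi q\ZZ\,.
\]
This is a $(p,q)$ torus knot. To conclude, we move the axis to the origin, reflect if necessary, and multiply $u$ and $\xi$ by a constant so that the angular velocity is $\Om$.
\end{proof}

\begin{remark}
Coprimality is used only to ensure that the tube is connected. The same proof yields the $(p,q)$ torus link whenever $p,q\geq2$ and $(p,q)\neq(3,3)$.
\end{remark}

\begin{remark}
Since $\cC$ is nowhere dense, $\nabla\Lambda$ vanishes on a dense open set, so our solutions are not of class $C^2$. We do not know whether there are smoother ones, or whether knots other than torus knots can occur in this regularity class.
\end{remark}

\section{Rigidity results}\label{S.rigid}

We close with the proofs of the two propositions from the Introduction.

\begin{proof}[Proof of Proposition~\ref{P.rigid1}]
Let $w:=u-\xi$. The curl of~\eqref{E.relative} gives $\omega\cdot\nabla w=w\cdot\nabla\omega$. Along each vortex line, this is a homogeneous linear ODE for $w$. Hence $w$ vanishes on the union of the vortex lines that meet $O$. This union is open, so on it $\omega=\curl\xi=2\Om e$. These vortex lines are therefore complete straight lines parallel to $e$, and the result follows.
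\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.rigid2}]
Let $\cD:=\supp\omega$. The field $u$ is harmonic on the connected set $\RR^3\setminus\cD$ and vanishes near infinity, so it vanishes on this whole set. The support of the vorticity is transported by the flow. Hence a particle starting at $x\notin\cD$ is outside $\cR_t\cD$ at each time $t$, and consequently it never moves. It follows that $\cR_t\cD=\cD$ for all $t$.

As $\cD$ is compact, the drift is zero and $\pd\cD$ is a smooth surface of revolution. Being a torus, it is generated by a Jordan curve in an open meridional half-plane. So $\cD$ is unknotted.
\end{proof}

\end{document}
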